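\documentclass[reqno,11pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{coro}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{notation}[teo]{Notation}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\bh}{\mathbf{h}}
\DeclareMathOperator{\cond}{cond}

\title{Dual functions and large moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Elliott--Halberstam estimate for smooth numbers, with all moduli and with the maximum over residue classes, up to level $30/59>1/2$. This follows from a bilinear estimate for arbitrary sequences that goes beyond the range of the large sieve.
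\end{abstract}

\maketitle

\section{Introduction}

Our main result is the following.

\begin{teo}
\label{smooth}
For every $\varepsilon,A>0$ there is some $C>0$ such that, if $x\ge 3$ and $(\log x)^C\le y\le x^{1/24}$, then
\begin{equation}
\label{EH}
\sum_{q\le x^{30/59-\varepsilon}y^{-12/59}}\ \max_{(a,q)=1}\left|\Psi(x,y;a,q)-\frac{\Psi_q(x,y)}{\varphi(q)}\right|\ll_{\varepsilon,A}\frac{\Psi(x,y)}{(\log x)^A}.
\end{equation}
\end{teo}

As usual, $\Psi(x,y)$ counts the integers up to $x$ with no prime factor exceeding $y$, while $\Psi(x,y;a,q)$ and $\Psi_q(x,y)$ count those among them that are congruent to $a$ mod $q$ and coprime to $q$, respectively. The range of moduli passes $x^{1/2}$ by a power of $x$ as soon as $y\le x^{1/24-5\varepsilon}$.

Estimates of the form (\ref{EH}) were known for moduli below $x^{1/2}$ \cite{G,FT,H}, and the problem of reaching $x^{1/2}$ is raised in the introduction of \cite{D}. Larger moduli have been treated when the maximum is dropped and a single integer $a$ is used for every $q$. In that setting the level $3/5$ was obtained in \cite{FT,D} and raised to $5/8$ in \cite{P1,P2}, and the level $153/256$ is available uniformly for $|a|\le x$ \cite{J,Y}.

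We deduce Theorem \ref{smooth} from a statement about general convolutions. Write
$$\Delta(f;q)=\max_{(a,q)=1}\Big|\sum_{n\equiv a\,(\mathrm{mod}\,q)}f(n)-\frac{1}{\varphi(q)}\sum_{(n,q)=1}f(n)\Big|.$$
A sequence $\beta$ supported on $(N,2N]$ has the \emph{Siegel--Walfisz property} if, for every $A>0$, we have $\Delta(\beta 1_{(\cdot,d)=1};k)\ll_A\tau(dk)^{O(1)}N(\log N)^{-A}$ uniformly in $d,k\ge1$.

\begin{teo}
\label{bilinear}
Let $\varepsilon,A,B>0$ and let $x=MN\ge 3$ with $M,N\ge x^{\varepsilon}$. Let $\alpha$ and $\beta$ be supported on $(M,2M]$ and $(N,2N]$, with $|\alpha(n)|,|\beta(n)|\le\tau(n)^B$, and suppose that one of them has the Siegel--Walfisz property. If
\begin{equation}
\label{range}
Q_0\le x^{-\varepsilon}\min\left(M^{12/11},\,M^{3/8}N^{5/8}\right),
\end{equation}
then $\sum_{q\le Q_0}\Delta(\alpha*\beta;q)\ll x(\log x)^{-A}$.
\end{teo}

The generalized Elliott--Halberstam conjecture \cite{BFI,Po2} predicts this bound for $Q_0=x^{1-\varepsilon}$, and the large sieve gives it for $Q_0=x^{1/2-\varepsilon}$ \cite{Mo}. Condition (\ref{range}) goes past the exponent $1/2$ whenever $M=x^{\mu}$ with $11/24<\mu<1/2$, and it reaches $30/59$ at $\mu=55/118$. The closest earlier result is the Type II estimate of Maynard \cite{Ma}. Building on \cite{Z,Po1}, it also keeps the maximum over residue classes beyond $x^{1/2}$, but it requires the moduli to have a divisor of prescribed size and so does not apply, for instance, to prime moduli. We stress that our interval for $\mu$ is too short to give (\ref{EH}) with the primes in place of the smooth numbers. It does suffice for integers with any other fixed number of prime factors to appear below $q^2$.

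\begin{coro}
\label{least}
Let $k\ge2$ and $\varepsilon,A>0$. For all but $O(Q(\log Q)^{-A})$ moduli $q\le Q$, every reduced class mod $q$ contains a product of exactly $k$ distinct primes of size at most $q^{59/30+\varepsilon}$.
\end{coro}

Thus, for almost all moduli and also for almost all prime moduli, the M\"obius function takes both signs in every reduced class below $q^{59/30+\varepsilon}$. For individual moduli, Matom\"aki and Ter\"av\"ainen \cite{MT}, improving on \cite{FR}, obtained the bound $q^{2+\varepsilon}$, which is also what the generalized Riemann hypothesis gives.

To describe the argument, let $b$ be a bounded function on an interval of length $QL$, so that a class to a modulus $q\asymp Q$ has about $L$ elements there. By the large sieve, $b$ can be biased on a proportion of at most about $1/L$ of these classes. The classes that matter for Theorem \ref{bilinear} are $a_qm^{-1}$ with $m\asymp M$, and they make up a proportion $1/K=M/Q$. The classical argument therefore works when $K<L$, which is the restriction $Q<x^{1/2}$. We will reach $K<L^{5/3}$. If $b$ were biased on these classes, a fourth moment over all classes would be larger than its diagonal terms can explain. That moment counts four-term linear patterns, so we may replace $b$ by a dual function of such patterns. A dual function only has quadratic structure, and by Weil's bound this cannot distinguish the classes $a_qm^{-1}$ from the others.

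Section \ref{periodic} collects what we need from the large sieve and provides a way of discarding small moduli without losses. In Section \ref{reductions} we reduce the results above to Theorem \ref{variance}, a bound for the variance of $b$ over a sparse set of classes. The estimates for dual functions are proved in Section \ref{transference}. They require $K<Q^{1/12}$, which accounts for the first term in (\ref{range}). In Section \ref{concentration} we control the integers that lie on unusually many biased classes. These have to be removed before the diagonal terms can be bounded, and the cost of doing so accounts for the exponent $5/3$ and hence for the second term in (\ref{range}). The pieces are assembled in Section \ref{final}.

The treatment of four-term patterns by differencing comes from Gowers \cite{Go}, and the idea of testing a sparse weight against dual functions comes from Green and Tao \cite{GT}. The higher order uniformity of phases such as $e(an^{-1}/q)$ was studied in \cite{FKM}. Repeated applications of the Cauchy--Schwarz inequality modelled on transference also appear, in a different way, in \cite{Ma}. Our handling of characters of small conductor follows Drappeau \cite{D}.

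\begin{notation}
We write $e(\xi)=e^{2\pi i\xi}$, and $m\sim M$ means $M<m\le2M$. Once $Q$ has been specified, $\E_d$ stands for $Q^{-1}\sum_{d\sim Q}$, and likewise for $\E_q$. If $v(n)=\int_{\R/\Z}e(\xi n)\,d\lambda(\xi)$ for a complex measure $\lambda$, the Wiener norm $\|v\|_{\W}$ is the total variation of $\lambda$. This norm is submultiplicative, and it is $O(\log 2P)$ for a bounded function of bounded variation supported on an interval of length $P\ge 1$.
\end{notation}

\section{Periodic parts}
\label{periodic}

We start by fixing the parameters with which we will work.

\begin{notation}
\label{parameters}
Let $\eta>0$ be small and let $Q$ be sufficiently large in terms of $\eta$. Let $I$ be a set of $H$ consecutive integers, where
$$H=QL,\qquad Q^{2\eta}\le L\le Q^{1/8},\qquad R=LQ^{-\eta}.$$
We write $X\lesssim Y$ if $|X|\ll_{\eta}Q^{C\eta}Y$ for an absolute constant $C$. In particular, logarithms and divisor functions of integers up to $Q^{O(1)}$ are $\lesssim1$, and $R^{-1}\lesssim L^{-1}$.
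\end{notation}

We will integrate two kinds of functions on $\Z$. If $f$ is finitely supported we set $\int f=H^{-1}\sum_nf(n)$, and if $f$ is periodic we let $\int f$ be its mean value. In both cases $\|f\|_p=(\int|f|^p)^{1/p}$ and $\hat f(\xi)=\int f\,e(-\xi\,\cdot)$, and we define the periodic functions
$$\Pi_kf(n)=\sum_{\substack{j\bmod k\\(j,k)=1}}\hat f(j/k)e(jn/k),\qquad E_df=\sum_{k|d}\Pi_kf.$$
For finitely supported $f$ we have $E_df(n)=\frac dH\sum_hf(n+dh)$. For periodic $f$ the function $E_df$ is the average of $f$ over classes mod $d$, and $E_kE_lf=E_{(k,l)}f$. In either case
\begin{equation}
\label{mobius}
\Pi_kf=\sum_{l|k}\mu(k/l)E_lf.
\end{equation}
Given a periodic function $u$ we put $u^\sharp=\sum_{k\le R}\Pi_ku$ and $u^\flat=u-u^\sharp$, and we abbreviate $E_d^\sharp f=(E_df)^\sharp$ and $E_d^\flat f=(E_df)^\flat$. If $u$ has period $d$, then
\begin{equation}
\label{adjoint}
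\int f\,\overline u=\int E_df\,\overline u,\qquad \int f\,\overline{u^\flat}=\int E_d^\flat f\,\overline u.
\end{equation}
If moreover $d\sim Q$, then $\|1_Iu\|_p\ll\|u\|_p$, and since $u^\sharp$ has at most $R\tau(d)$ frequencies,
\begin{equation}
\label{sharp}
\|u^\sharp\|_{\W}\lesssim L^{1/2}\|u^\sharp\|_2.
\end{equation}
By (\ref{mobius}), a function $b$ supported on $I$ with $|b|\le1$ satisfies
\begin{equation}
\label{bounded}
|E_d^\flat b|\ll\tau(d)^2\qquad(d\sim Q).
\end{equation}

In this notation, the large sieve and its dual \cite[Chapter 7]{IK} read
\begin{equation}
\label{LS}
\sum_{k\le P}\|\Pi_kf\|_2^2\le\Big(1+\frac{P^2}{H}\Big)\|f\|_2^2,\qquad\|1_Iu\|_2^2\le\Big(1+\frac{P^2}{H}\Big)\|u\|_2^2,
\end{equation}
for $f$ supported on $I$ and for periodic $u$ with $u=\sum_{k\le P}\Pi_ku$. They hold equally for the translates of $I$.

\begin{lema}
\label{flat}
If $f$ is supported on $I$ and $U_d$ has period $d$ for each $d\sim Q$, then
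$$\E_d\|E_d^\flat f\|_2^2\lesssim L^{-1}\|f\|_2^2,\qquad\|1_I\E_dU_d^\flat\|_2^2\lesssim L^{-1}\E_d\|U_d\|_2^2.$$
\end{lema}

\begin{proof}
The first average is at most $\sum_{R<k\le2Q}\frac2k\|\Pi_kf\|_2^2$. Applying (\ref{LS}) on dyadic ranges of $k$ bounds this by $O((R^{-1}+Q/H)\|f\|_2^2)$. The second inequality is dual to the first by (\ref{adjoint}).
\end{proof}

For a bounded function, the large sieve can be localized to a residue class.

\begin{lema}
\label{local}
Let $b$ be supported on $I$ with $|b|\le1$ and let $k,P\le H$. Then, at every point,
$$\sum_{l:\,[k,l]\le P}E_k|\Pi_lb|^2\lesssim1+\frac{P^2}{H}.$$
\end{lema}

\begin{proof}
For a multiple $m$ of $k$ let $u_m=\sum_{l:\,[k,l]=m}\Pi_lb$. The frequencies involved form the set $\Omega_m$ of those $\xi\in\mathbb{Q}/\Z$ for which $k\xi$ has denominator $m/k$. This set is invariant under translation by $1/k$. Hence, if $1_r$ is the indicator function of the class $r$ mod $k$, we have $1_ru_m=\sum_{\xi\in\Omega_m}\widehat{b1_r}(\xi)e(\xi\,\cdot)$. As $\|b1_r\|_2^2\ll1/k$, we get from (\ref{LS}) that
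\begin{equation}
\label{um}
\sum_{\substack{m\le P\\k|m}}E_k|u_m|^2(r)=k\sum_{\substack{m\le P\\k|m}}\sum_{\xi\in\Omega_m}|\widehat{b1_r}(\xi)|^2\ll1+\frac{P^2}{H}.
\end{equation}
If $[k,l]=m$, then $\Pi_lb=\Pi_lu_m$, so (\ref{mobius}) and the Cauchy--Schwarz inequality give $|\Pi_lb|^2\le\tau(l)\sum_{l'|l}E_{l'}|u_m|^2$. Therefore
$$E_k|\Pi_lb|^2\le\tau(l)^2\sum_{k'|k}E_{k'}E_k|u_m|^2.$$
Each $m$ arises from at most $\tau(m)$ values of $l$, and the claim follows from (\ref{um}).
\end{proof}

The next lemma expresses $E_d^\flat f$ as a plain average over a class. The correction is placed outside $I$, which will keep the diagonal terms simple.

\begin{lema}
\label{extension}
Let $f$ be supported on $I$ and let $i\in\{1,2,3\}$. There is a function $f^{(i)}$, supported on $I\cup(I+iH)$ and equal to $f$ on $I$, such that $\|f^{(i)}\|_2\ll\|f\|_2$ and
$$E_df^{(i)}=E_d^\flat f+O(Q^{-10}\|f\|_2)$$
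for every $d\sim Q$. If $|f|\le1$, then also $\|f^{(i)}\|_4\lesssim1$.
\end{lema}

\begin{proof}
Fix a smooth function $\psi$, compactly supported in $(0,1)$ and of integral one. Writing $I=(n_0,n_0+H]$, we set
$$\psi_i(n)=\psi\Big(\frac{n-n_0}{H}-i\Big),\qquad u=\sum_{k\le R}\Pi_kf,\qquad f^{(i)}=f-\psi_iu.$$
If $(j,k)=1$, $k\le R$ and $k\nmid d$, then $jd/k$ is at distance at least $1/R$ from the integers, while $H/(dR)\ge Q^\eta/2$. So Poisson summation gives
$$E_d\big(\psi_i\,e(j\cdot/k)\big)=1_{k|d}\,e(j\cdot/k)+O(Q^{-20}),$$
and the formula for $E_df^{(i)}$ follows. The bound for $\|f^{(i)}\|_2$ is a consequence of (\ref{LS}).

Now let $|f|\le1$. The frequencies of $u^2$ have denominators at most $R^2\le H^{1/2}$, so by (\ref{LS}) it is enough to prove $\|u\|_4\lesssim1$. We use an orthogonality argument of the kind introduced by Ionescu and Wainger \cite{IW}. When $\int|u|^4$ is expanded, a quadruple $(k_1,\ldots,k_4)$ can only contribute if each entry divides the least common multiple of the other three. In that case $k_r$ is the least common multiple of the three numbers $k_{rs}=(k_r,k_s)$ with $s\ne r$. We take the six numbers $k_{rs}$ as the variables of summation. Each of them occurs in exactly two of the four factors, so applying the Cauchy--Schwarz inequality to them one at a time gives
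\begin{align*}
\int|u|^4&\le\int\Big(\sum_{k\le R}\tau(k)^3|\Pi_kf|^2\Big)^2\\
&\lesssim\sum_{k\le R}\int|\Pi_kf|^2\sum_{l\le R}E_k|\Pi_lf|^2.
\end{align*}
This is $\lesssim1$ by Lemma \ref{local} with $P=R^2$ and by (\ref{LS}).
\end{proof}

\section{Basic reductions}
\label{reductions}

Here we reduce the results of the introduction to a single inequality. We may assume that $\varepsilon<1/100$ and that $x$ is large. For a Dirichlet character $\chi$ write $f(\chi)=\sum_nf(n)\chi(n)$, and let
$$\Delta_T(f;q)=\max_{(a,q)=1}\frac{1}{\varphi(q)}\Big|\sum_{\substack{\chi\bmod q\\\cond\chi>T}}\overline{\chi}(a)f(\chi)\Big|,$$
so that $\Delta_1=\Delta$. For smooth numbers, the characters left out of $\Delta_T$ are covered by the following consequence of Harper's work \cite{H}.

\begin{prop}[{\cite[Lemme 5]{D}}]
\label{harper}
There are constants $c_0,C_0>0$ such that, if $(\log x)^{C_0}\le y\le x$ and $f$ is the indicator function of the $y$-smooth integers up to $x$, then for every $A>0$
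$$\sum_{q\le x}\frac{1}{\varphi(q)}\sum_{\substack{\chi\bmod q\\1<\cond\chi\le x^{c_0}}}|f(\chi)|\ll_A\Psi(x,y)\left((\log x)^{-A}+y^{-c_0}\right).$$
\end{prop}

For the remaining characters we will obtain a power saving.

\begin{teo}
\label{power}
Let $\alpha,\beta$ and $Q_0$ be as in Theorem \ref{bilinear}, but without the Siegel--Walfisz property. There is some $c>0$, depending only on $\varepsilon$, such that for $1\le T\le x^c$ we have
$$\sum_{q\le Q_0}\Delta_T(\alpha*\beta;q)\ll_{\varepsilon,B}\frac{x(\log x)^{O_B(1)}}{T}.$$
\end{teo}

Theorem \ref{bilinear} follows by taking $T$ to be a large power of $\log x$. Indeed, if $\beta$ is the sequence with the Siegel--Walfisz property, then each of the at most $T^2$ characters mod $q$ of conductor $k\in(1,T]$ satisfies $|\beta(\chi)|\le k\Delta(\beta1_{(\cdot,q)=1};k)$, and their contribution is acceptable.

To get Corollary \ref{least} for $q\sim Q$, apply Theorem \ref{bilinear} with $Q_0=2Q$, $M=Q^{11/12+\varepsilon/3}$, $N=Q^{21/20+\varepsilon/3}$ and with $\varepsilon/7$ in place of $\varepsilon$. Let $\beta$ be the indicator function of the primes in $(N,2N]$, and $\alpha$ that of the products of $k-1$ distinct primes from $(M^{1/(k-1)},(2M)^{1/(k-1)}]$. The main term is $\gg MNQ^{-1}(\log Q)^{-k}$ for every $q\sim Q$, so it exceeds $\Delta(\alpha*\beta;q)$ with $O(Q(\log Q)^{-A})$ exceptions.

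\begin{proof}[Proof of Theorem \ref{smooth} assuming Theorem \ref{power}]
Let $Q_0=x^{30/59-\varepsilon}y^{-12/59}$, let $f$ be as in Proposition \ref{harper} and let $T$ be a sufficiently small fixed power of $x$. We have $\Psi(x,y)\ge\Psi(x,(\log x)^C)=x^{1-1/C+o(1)}$. By Proposition \ref{harper}, it is therefore enough to save a fixed power of $x$ in $\sum_{q\le Q_0}\Delta_T(f;q)$ and then take $C$ large.

The integers $n\le x^{1-\varepsilon}$ trivially contribute $O(T^2x^{1-\varepsilon}\log x)$. Put $M_0=Q_0^{11/12}x^{\varepsilon}$ and note that $x^{11/24}\le M_0\le M_0y\le x^{1/2+\varepsilon}$. Write $P^+$ and $P^-$ for the largest and smallest prime factor. Listing the prime factors in increasing order, we see that each remaining $n$ has a unique factorization $n=mr$ with
$$m/P^+(m)\le M_0<m,\qquad r>1,\qquad P^+(m)\le P^-(r).$$
Only two conditions involve both $m$ and $r$. The first is $0\le P^-(r)-P^+(m)\le x$, which we expand into additive characters. The second is $x^{1-\varepsilon}<mr\le x$. At integers, its indicator function coincides with a trapezoidal function of $\log m+\log r$ with slopes $O(x)$, to which we apply Fourier inversion. Each step costs a factor $O(\log x)$. After a dyadic decomposition we are left with convolutions of bounded sequences whose lengths satisfy $M_0\le M\le M_0y$ and $x^{1-\varepsilon}/4\le MN\le x$. For these we have $M^{12/11}\ge Q_0x^{\varepsilon}$ and
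$$M^3N^5\gg x^{5-7\varepsilon}Q_0^{-11/6}y^{-2}=Q_0^8\,x^{17\varepsilon/6}.$$
Hence Theorem \ref{power} applies with $\varepsilon/3$ in place of $\varepsilon$ and gives the required saving.
\end{proof}

We now isolate the only property of the classes $am^{-1}$ that we will use. We adopt Notation \ref{parameters} and write $\partial_tw(n)=w(n)w(n+t)$.

\begin{defi}
\label{uniform}
Let $q\sim Q$ and $K\ge1$. A function $\nu$ of period $q$ is a \emph{$K$-uniform weight} if $0\le\nu\le Q^\eta K$ and $\nu\le1+w$ for some real function $w$ of period $q$ such that, for every $t\in\Z$,
$$\|\hat w\|_\infty\le KQ^{-1/2+\eta},\qquad\|\widehat{\partial_tw}\|_\infty\le K^2Q^{-1/2+\eta}(t,q)^{1/2}.$$
\end{defi}

Fix a smooth function $\Phi\ge0$ of integral one that is supported on $[1/2,3]$ and positive on $[1,2]$.

\begin{lema}
\label{weil}
Let $q\sim Q$ have squarefull part $q_0\le Q^\eta$, let $(a,q)=1$ and put $K=\max(1,Q/M)$. Then
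\begin{equation}
\label{nu}
\nu(n)=\frac qM\sum_{m:\,mn\equiv a\,(\mathrm{mod}\,q)}\Phi(m/M)
\end{equation}
is a $K$-uniform weight.
\end{lema}

\begin{proof}
Clearly $0\le\nu\ll K$. By Poisson summation, $\nu(n)=1_{(n,q)=1}+w(n)$ with
$$w(n)=1_{(n,q)=1}\sum_{k\ne0}\hat\Phi(kM/q)\,e(kan^{-1}/q),$$
where $\hat\Phi$ is the Fourier transform on $\R$. Since $\sum_{k\ne0}|\hat\Phi(k\theta)|\ll1/\theta$ for all $\theta>0$, we have
\begin{equation}
\label{ksum}
\sum_{k\ne0}|\hat\Phi(kM/q)|\,(k,q)^{1/2}\ll\tau(q)K.
\end{equation}
The estimate for $\hat w$ now follows from the bound $\tau(q)(k,q)^{1/2}q^{1/2}$ for the Kloosterman sum $S(ka,j;q)$ \cite[Corollary 11.12]{IK}. For $\partial_tw$ we need to consider
$$\sum_{\substack{n\bmod q\\(n(n+t),q)=1}}e\Big(\frac{kan^{-1}+k'a(n+t)^{-1}+jn}{q}\Big).$$
This factors into a sum mod $q_0$ and a sum mod $p$ for each prime $p$ dividing $q/q_0$. If $p\nmid kt$, the phase mod $p$ is a rational function of bounded degree with a simple pole at $0$, and the sum is $O(p^{1/2})$ by Weil's theorem (see \cite[Section 4]{Po1}). Bounding the other factors trivially, we find that the whole sum is at most $\tau(q)^{O(1)}(q_0q)^{1/2}(k,q)^{1/2}(t,q)^{1/2}$. We conclude by using (\ref{ksum}) for $k$ and $k'$.
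\end{proof}

Everything then rests on the following estimate.

\begin{teo}
\label{variance}
Assume Notation \ref{parameters} and let $1\le K\le Q^{1/8}$. For each $q\sim Q$ let $\nu_q$ be a $K$-uniform weight of period $q$. Then every function $b$ supported on $I$ with $|b|\le1$ satisfies
$$\E_q\int\nu_q|E_q^\flat b|^2\lesssim\left(KL^{-5/3}+K^{3/2}Q^{-1/8}\right)^{1/4}.$$
\end{teo}

For comparison, Lemma \ref{flat} bounds the left-hand side by $K/L$.

\begin{proof}[Proof of Theorem \ref{power} assuming Theorem \ref{variance}]
Let $P=x^{1/2-\varepsilon}$. We first note that
\begin{multline}
\label{classical}
\sum_{q\le x}\frac{1}{\varphi(q)}\sum_{\substack{\chi\bmod q\\T<\cond\chi\le P}}|\alpha(\chi)\beta(\chi)|\\
\ll x^{1/2}(\log x)^{O_B(1)}\Big(P+M^{1/2}+N^{1/2}+\frac{x^{1/2}}{T}\Big).
\end{multline}
To see this, write $q=dk$ with $k=\cond\chi$, use $\varphi(q)\ge\varphi(d)\varphi(k)$, and on each dyadic range of $k$ apply the multiplicative large sieve \cite[Theorem 7.13]{IK} to $\alpha1_{(\cdot,d)=1}$ and $\beta1_{(\cdot,d)=1}$. This disposes of the moduli $q\le P$. For the others, it shows that it suffices to save a fixed power of $x$ in $\sum_{q\sim Q}\Delta_R(\alpha*\beta;q)$, for each $P\le Q\le Q_0$ and some $R\in[x^c,P]$. By the divisor bound we may assume $|\alpha|,|\beta|\le1$.

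From $P\le Q_0$ and (\ref{range}) we get $M\le N$ and $Q\le x^{6/11}$. With $K=\max(1,Q/M)$, the same condition gives $K\le Q^{1/12-\varepsilon}$ and $K^{3/5}Q\le x^{-\varepsilon}N$. We choose $H=\lceil K^{3/5}Q^{1+\varepsilon}\rceil$ and take $\eta$ small in terms of $\varepsilon$. Then $H\le N$, the parameters $L$ and $R$ are admissible, and the bound of Theorem \ref{variance} is $O(Q^{-\varepsilon/4})$. Cover $(N,2N]$ by $O(N/H)$ disjoint intervals $I$ of length $H$, fix one of them and put $b=\beta1_I$.

A character $\chi$ mod $q$ of conductor larger than $R$ has mean zero on every class to a modulus $k|q$ with $k\le R$. Hence $\chi^\sharp=0$ and $b(\chi)=H\int\chi E_q^\flat b$. If $a$ attains the maximum in $\Delta_R(\alpha*b;q)$, we thus have
$$\Delta_R(\alpha*b;q)=\frac{H}{\varphi(q)}\Big|\sum_{\cond\chi>R}\overline\chi(a)\alpha(\chi)\int\chi E_q^\flat b\Big|.$$
The same sum taken over all characters mod $q$ equals
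$$\frac{\varphi(q)}{q}\sum_{(m,q)=1}\alpha(m)E_q^\flat b(am^{-1})\ll M\int\nu_q|E_q^\flat b|,$$
where $\nu_q$ is the function (\ref{nu}). The characters we have added satisfy $\sum|\alpha(\chi)|^2\ll M^2$ by the multiplicative large sieve, because $R^2\le M$. By Bessel's inequality they contribute $O(M\|E_q^\flat b\|_2)$. Therefore
$$\Delta_R(\alpha*b;q)\ll\frac{MH}{\varphi(q)}\Big(\int\nu_q|E_q^\flat b|+\|E_q^\flat b\|_2\Big).$$

We have $\int\nu_q\ll1$ for every $q$, so the bracket is $O(\tau(q)^2)$ by (\ref{bounded}). We use this for the $O(Q^{1-\eta/2})$ moduli whose squarefull part exceeds $Q^\eta$, and then replace their weights by zero. All the weights are now $K$-uniform by Lemma \ref{weil}. By the Cauchy--Schwarz inequality, Theorem \ref{variance} and Lemma \ref{flat}, the sum of the bracket over the other moduli is $O(Q^{1-\varepsilon/8})$. Adding up over the intervals $I$ we obtain $\sum_{q\sim Q}\Delta_R(\alpha*\beta;q)\ll xQ^{-\eta/3}$.
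\end{proof}

\begin{notation}
From now on $K$ and the weights $\nu_q$ are those of Theorem \ref{variance}, and $w_q$ is the function attached to $\nu_q$ by Definition \ref{uniform}. Note that for $k|q$ with $k\le R$ we have
\begin{equation}
\label{numean}
E_k\nu_q\le1+R\|\hat w_q\|_\infty\ll1.
\end{equation}
In particular $\int\nu_q\ll1$.
\end{notation}

\section{Transference}
\label{transference}

We will now show that the weights $\nu_q$ may be replaced by $1$ when they are tested against dual functions. Let $J=\bigcup_{i=0}^3(I+iH)$, an interval of length $4H$. Throughout, $h_1,h_2,h_3$ denote nonzero integers of absolute value at most $4L$ with $h_1\ne h_2$, and $\bh=(h_1,h_2,h_3)$. For a given $q\sim Q$ we set
$$\kappa(h_1,h_2)=\frac{L\,(h_1,q)^{1/2}(h_2,q)^{1/2}}{|h_1-h_2|},\qquad\kappa(\bh)=\kappa(h_1,h_2)\frac{L\,(h_3,q)}{|h_3|}.$$
Both quantities are $\gg1$. Bounding the product of square roots by $(h_1,q)+(h_2,q)$, we also see that
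\begin{equation}
\label{kappa}
\sum_{h_1,h_2}\kappa(h_1,h_2)\lesssim L^2,\qquad\sum_{\bh}\kappa(\bh)\lesssim L^3.
\end{equation}
We will repeatedly use that, for $u$ of period $q$ and $f$ finitely supported or periodic,
\begin{equation}
\label{pairing}
\Big|\int uf\Big|\le\|\hat u\|_\infty\|E_qf\|_{\W}.
\end{equation}

The first step concerns three-term patterns. Their Wiener norm may be as large as $L$, but this loss disappears after reducing mod $q$.

\begin{lema}
\label{wiener}
Let $f_1,f_2$ be supported on $J$, let $\gamma$ and $v$ have finite Wiener norm and put
$$u(n)=\frac{v(n)}{Q}\sum_{d\in\Z}\gamma(d)f_1(n+dh_1)f_2(n+dh_2).$$
Then, with $\Lambda=\|v\|_{\W}\|\gamma\|_{\W}\|f_1\|_2\|f_2\|_2$, we have $\|u\|_{\W}\le L\Lambda$ and $\|E_qu\|_{\W}\ll\kappa(h_1,h_2)\Lambda$ for every $q\sim Q$.
\end{lema}

\begin{proof}
Since $h_1\ne h_2$, a phase $e(\xi n+\zeta d)$ can be written as $e(\xi_1(n+dh_1))e(\xi_2(n+dh_2))$ and absorbed into $f_1$ and $f_2$. So we may assume $v=\gamma=1$. Let $h=h_2-h_1$. The pairs $(n,d)\in\Z^2$ correspond bijectively to the triples of integers $(r,z_1,z_2)$ with $0\le r<|h|$ through $n+dh_i=r+hz_i$, and then $n=r+h_2z_1-h_1z_2$. Writing $S_{i,r}(\xi)=\sum_zf_i(r+hz)e(-\xi z)$, we obtain
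$$H|\hat u(\xi)|\le\frac1Q\sum_r|S_{1,r}(h_2\xi)|\,|S_{2,r}(-h_1\xi)|.$$
Integrating over $\xi\in\R/\Z$ and using the Cauchy--Schwarz inequality and Parseval's identity, we get $\|u\|_{\W}\le Q^{-1}H\|f_1\|_2\|f_2\|_2$.

For the second claim we sum over $\xi=j/q$ instead. The variable $z$ runs over an interval of length $O(H/|h|)$, and $q\ll H/|h|$. By orthogonality it follows that
$$\sum_{j\bmod q}|S_{1,r}(h_2j/q)|^2\ll\frac{H\,(h_2,q)}{|h|}\sum_z|f_1(r+hz)|^2,$$
and similarly for $S_{2,r}$. The Cauchy--Schwarz inequality in $j$ and $r$ finishes the proof.
\end{proof}

\begin{defi}
The \emph{dual function} of three functions $f_1,f_2,f_3$ supported on $J$ is
$$D(n)=1_I(n)\,\E_d\Big(\frac dH\Big)^3\sum_{\bh}f_1(n+dh_1)f_2(n+dh_2)f_3(n+dh_3).$$
\end{defi}

The restriction $|h_i|\le4L$ is automatic here. It will be important that the next lemma only asks for an $L^2$ bound on $f_3$.

\begin{lema}
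\label{dual}
Let $D$ be the dual function of $f_1,f_2,f_3$, where $\|f_1\|_4,\|f_2\|_4,\|f_3\|_2\le1$. Then, for every $q\sim Q$ and $\xi\in\R$,
\begin{align}
\int w_q\,e(\xi\,\cdot)D&\lesssim KQ^{-1/4},\label{dual1}\\
\int w_q|E_qD|^2&\lesssim KQ^{-1/4},\label{dual2}\\
\int w_q|D|^2&\lesssim L^{1/2}KQ^{-1/4}.\label{dual3}
\end{align}
\end{lema}

\begin{proof}
Write $w=w_q$ and $\gamma(d)=1_{d\sim Q}(d/Q)^3$, so that $\|\gamma\|_{\W}\lesssim1$. We have $D=L^{-3}\sum_{\bh}D_{\bh}$ with $D_{\bh}(n)=H^{-1}\sum_m\mathcal{A}_{\bh}(n,m)f_3(m)$, where
$$\mathcal{A}_{\bh}(n,n+dh_3)=L\,1_I(n)\gamma(d)f_1(n+dh_1)f_2(n+dh_2)$$
and $\mathcal{A}_{\bh}(n,m)=0$ if $h_3\nmid m-n$. In each of the three estimates we will remove $f_3$ by the Cauchy--Schwarz inequality. This leads to the functions
$$G_{\bh,t}(n)=\frac1H\sum_m\mathcal{A}_{\bh}(n,m)\overline{\mathcal{A}_{\bh}(n+t,m)}.$$
They vanish unless $|t|\le H$ and $t=zh_3$ for an integer $|z|\le Q$, and in that case
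$$G_{\bh,t}(n)=\frac LQ1_I(n)1_I(n+t)\sum_d\gamma(d)\gamma(d-z)f_1'(n+dh_1)f_2'(n+dh_2),$$
with $f_i'(n)=f_i(n)\overline{f_i(n+z(h_3-h_i))}$. Since $\|f_i'\|_2\le\|f_i\|_4^2\le1$, Lemma \ref{wiener} shows that, for every $v$,
\begin{equation}
\label{G}
\|G_{\bh,t}\|_{\W}\lesssim L^2,\qquad\|E_q(vG_{\bh,t})\|_{\W}\lesssim L\kappa(h_1,h_2)\|v\|_{\W}.
\end{equation}
We will combine this with (\ref{pairing}), Definition \ref{uniform} and the bound $\sum_{|z|\le P}(z,q)^{1/2}\lesssim P$, which is valid for $P\ge Q^{1/2}$.

To begin with,
$$\Big|\int w\,e(\xi\,\cdot)D_{\bh}\Big|^2\le\frac1H\sum_t\Big|\int\partial_tw\,G_{\bh,t}\Big|\lesssim\kappa(\bh)K^2Q^{-1/2},$$
and (\ref{dual1}) follows from (\ref{kappa}).

Next, for two triples $\bh$ and $\bh'$ we have
$$\int w\,E_qD_{\bh}\overline{E_qD_{\bh'}}=\frac{q}{H^2}\sum_{n\equiv n'\,(\mathrm{mod}\,q)}w(n)D_{\bh}(n)\overline{D_{\bh'}(n')}.$$
We apply the Cauchy--Schwarz inequality in the arguments of both copies of $f_3$ at once. The square of the absolute value is then at most
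\begin{multline*}
\frac{q}{H^2}\sum_{t\equiv t'\,(\mathrm{mod}\,q)}\int\partial_tw\,E_qG_{\bh,t}\overline{E_qG_{\bh',t'}}\\
\lesssim\kappa(h_1,h_2)\kappa(h_1',h_2')K^2Q^{-3/2}\sum_{\substack{|z|,|z'|\le Q\\zh_3\equiv z'h_3'\,(\mathrm{mod}\,q)}}(zh_3,q)^{1/2}.
\end{multline*}
Each $z$ allows $O((h_3',q))$ values of $z'$, so this is $\lesssim\kappa(\bh)\kappa(\bh')K^2Q^{-1/2}$. Together with (\ref{kappa}), this gives (\ref{dual2}).

The same application of the Cauchy--Schwarz inequality yields
$$\Big|\int wD_{\bh}\overline{D_{\bh'}}\Big|^2\le\frac1H\sum_t\int\partial_tw\,G_{\bh,t}\overline{G_{\bh',t}}.$$
Here $t$ is a multiple of $[h_3,h_3']\le16L^2$ and $|t|\le H$. Using (\ref{G}) with $v=\overline{G_{\bh',t}}$, we bound the right-hand side by
$$\lesssim L^3\kappa(h_1,h_2)K^2Q^{-1/2}\frac{(h_3h_3',q)^{1/2}}{[h_3,h_3']}\ll L\,(h_3,h_3')\,\kappa(\bh)\kappa(\bh')K^2Q^{-1/2}.$$
As $\sum_{h_3,h_3'}(h_3,h_3')\lesssim L^2$, we obtain (\ref{dual3}) from (\ref{kappa}) and the Cauchy--Schwarz inequality in $\bh$ and $\bh'$.
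\end{proof}

We will apply Lemma \ref{dual} through the following corollary.

\begin{coro}
\label{transfer}
Let $D$ be the dual function of $f_1,f_2,f_3$, where $\|f_1\|_4,\|f_2\|_4\lesssim1$. Let $s=D-1_Iv$ and suppose that $\|f_3\|_2+\|v\|_{\W}+L^{1/2}\|s\|_2\lesssim Y$. Then
\begin{align}
\E_q\int\nu_q|E_q^\flat s|^2&\lesssim L^{-1}\|s\|_2^2+KQ^{-1/4}Y^2,\label{T1}\\
\E_q\int\nu_q|s|^2&\lesssim\|s\|_2^2+L^{1/2}KQ^{-1/4}Y^2.\label{T2}
\end{align}
\end{coro}

\begin{proof}
We use $\nu_q\le1+w_q$. The constant $1$ gives the first term on each right-hand side, in the case of (\ref{T1}) by Lemma \ref{flat}. Since $\sum_{j\bmod q}|\widehat{1_I}(j/q-\xi)|\lesssim1$ for every $\xi$, we have
\begin{equation}
\label{cutoff}
\|E_q(1_Iu)\|_{\W}\lesssim\|u\|_{\W}
\end{equation}
for every $u$ of finite Wiener norm. Now $E_q^\flat s=E_qD-v'$ with $v'=E_q(1_Iv)+E_q^\sharp s$, and $\|v'\|_{\W}\lesssim Y$ by (\ref{cutoff}), (\ref{sharp}) and (\ref{LS}). By (\ref{adjoint}),
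$$\int w_q|E_q^\flat s|^2=\int w_q|E_qD|^2-2\,\mathrm{Re}\int w_q\overline{v'}D+\int w_q|v'|^2.$$
These three terms are $\lesssim KQ^{-1/4}Y^2$ by (\ref{dual2}), (\ref{dual1}) and (\ref{pairing}), respectively. For (\ref{T2}) we expand $\int w_q|D-1_Iv|^2$ in the same way and use (\ref{dual3}), (\ref{dual1}), (\ref{pairing}) and (\ref{cutoff}).
\end{proof}

\section{Concentration}
\label{concentration}

Fix a function $b$ as in Theorem \ref{variance} and write
$$B_d=E_d^\flat b,\qquad F_d=|B_d|^2,\qquad\rho=\E_dF_d.$$
By (\ref{bounded}) and Lemma \ref{flat},
\begin{equation}
\label{F}
0\le F_d\lesssim1,\qquad\E_d\int F_d\lesssim L^{-1}.
\end{equation}
The number $\rho(n)$ measures the bias of $b$ on the classes passing through $n$, and its mean is $\lesssim L^{-1}$. Our aim in this section is to show that it is rarely much larger than that, even from the point of view of the weights $\nu_q$.

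\begin{lema}
\label{rho}
We have $\|1_I\rho\|_2\lesssim L^{-1}$.
\end{lema}

\begin{proof}
Put $\rho_k=\E_d1_{k|d}E_kF_d$, so that $\rho=\E_dF_d^\flat+\sum_{k\le R}\Pi_k\rho_k$. The first term is acceptable by Lemma \ref{flat} and (\ref{F}). For the second, (\ref{LS}) gives
$$\Big\|1_I\sum_{k\le R}\Pi_k\rho_k\Big\|_2^2\ll\sum_{k\le R}\|\rho_k\|_1\|\rho_k\|_\infty.$$
By (\ref{F}) we have $\sum_k\|\rho_k\|_1\le\E_d\tau(d)\int F_d\lesssim L^{-1}$. On the other hand, $F_d\le\tau(d)\sum_{l|d,\,l>R}|\Pi_lb|^2$, and so
$$\rho_k\lesssim\sum_{l:\,R<[k,l]\le2Q}\frac{E_k|\Pi_lb|^2}{[k,l]}\lesssim\frac1R+\frac QH\lesssim L^{-1},$$
where we applied Lemma \ref{local} on dyadic ranges of $[k,l]$.
\end{proof}

In order to insert the weights we separate the diagonal terms of $F_d$. With $b^{(1)}$ and $b^{(2)}$ as in Lemma \ref{extension}, let
$$F_d^*(n)=\Big(\frac dH\Big)^2\sum_{h_1,h_2}b^{(1)}(n+dh_1)\overline{b^{(2)}(n+dh_2)},$$
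where $h_1$ and $h_2$ are nonzero and distinct, as before. For $n\in I$, this differs from $E_db^{(1)}\overline{E_db^{(2)}}$ only by the terms with $h_1=h_2$ or $h_1h_2=0$. Since $b^{(1)}\overline{b^{(2)}}=|b|^2$, we have on $I$
\begin{equation}
\label{diagonal}
F_d=F_d^*+\frac dHE_d|b|^2+\frac{2d}{H}\,\mathrm{Re}(\overline bB_d)+O(L^{-2}).
\end{equation}
In particular $|F_d-F_d^*|\lesssim L^{-1}$ on $I$.

\begin{lema}
\label{exceptional}
Let $\omega=1+\E_q\nu_q$ and $\mathcal{E}=\{n\in I:\rho(n)>L^{-2/3}\}$. Then $\int1_{\mathcal{E}}\,\omega\lesssim L^{-2/3}$.
\end{lema}

\begin{proof}
It is enough to prove that $\int1_I\omega\rho^2\lesssim L^{-2}$. By (\ref{diagonal}) and (\ref{numean}) we may replace $1_I\rho$ by $\rho^*=1_I\E_dF_d^*$, and $\|\rho^*\|_2\lesssim L^{-1}$ by Lemma \ref{rho}. So it remains to bound $\int w_q|\rho^*|^2$. Lemma \ref{wiener}, with $\gamma(d)=1_{d\sim Q}(d/Q)^2$ and $v=1_I$, shows that $\|\rho^*\|_{\W}\lesssim L$. Applying it again with $v=\overline{\rho^*}$ and using (\ref{kappa}), we get $\|E_q|\rho^*|^2\|_{\W}\lesssim L$. Hence (\ref{pairing}) gives
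$$\int w_q|\rho^*|^2\lesssim LKQ^{-1/2}\le L^{-2},$$
because $K,L\le Q^{1/8}$.
\end{proof}

\section{Bounding the variance}
\label{final}

We are ready to prove Theorem \ref{variance}. We keep the notation of the previous section and write
$$V=\E_q\int\nu_qF_q,\qquad\delta=KL^{-5/3}+K^{3/2}Q^{-1/8}.$$
We have $V\lesssim1$ by (\ref{numean}) and (\ref{F}), so we may assume $\delta\le1$. Consider the function
$$g=1_I\E_q(\nu_qB_q)^\flat.$$
By (\ref{adjoint}), every $u$ supported on $I$ satisfies
\begin{equation}
\label{test}
\int u\,\overline g=\E_q\int\nu_q\overline{B_q}E_q^\flat u.
\end{equation}
From (\ref{mobius}), (\ref{bounded}) and (\ref{numean}) we see that $|(\nu_qB_q)^\sharp|\lesssim1$, and therefore $|g|\lesssim\omega$. Now set
$$f=g1_{I\setminus\mathcal{E}},\qquad Y=\|f\|_2,\qquad Z=\E_d\int F_d|E_d^\flat f|^2.$$
Taking $u=b$ in (\ref{test}) and using Lemma \ref{exceptional}, we find
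\begin{equation}
\label{VY}
V\le\|g\|_1\lesssim Y+L^{-2/3}.
\end{equation}
Taking $u=f$ instead, and using the Cauchy--Schwarz inequality with $\int\nu_q^2\lesssim K$, we get
\begin{equation}
\label{YZ}
Y^4\lesssim KZ.
\end{equation}
The large sieve, in the form of Lemma \ref{flat}, gives $Z\lesssim L^{-1}Y^2$. The following improvement is what we need.

\begin{prop}
\label{fourth}
We have $Z\lesssim\left(L^{-5/3}+K^{1/2}Q^{-1/8}\right)(1+Y^2)$.
\end{prop}

\begin{proof}
Define
$$U_d=\Big(F_d-\frac dHE_d|b|^2\Big)E_d^\flat f,\qquad s_0=1_I\E_dU_d^\flat.$$
The function $U_d$ has period $d$, and the term subtracted from $F_d$ is $O(L^{-1})$. By (\ref{adjoint}) and Lemma \ref{flat}, this implies
\begin{equation}
\label{Zs}
Z\lesssim\Big|\int s_0\overline f\Big|+L^{-2}Y^2.
\end{equation}
Likewise $\E_d\|U_d\|_2^2\lesssim Z+L^{-3}Y^2\lesssim L^{-1}Y^2$. Writing $v=\E_dU_d^\sharp$, we deduce from Lemma \ref{flat} and (\ref{sharp}) that
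\begin{equation}
\label{s0}
\|s_0\|_2\lesssim L^{-1/2}Z^{1/2}+L^{-2}Y,\qquad\|v\|_{\W}\lesssim Y.
\end{equation}

We next approximate $s_0$ by a function to which Corollary \ref{transfer} applies. Let $D$ be the dual function of $b^{(1)}$, $\overline{b^{(2)}}$ and $f^{(3)}$, that is,
$$D=1_I\E_dF_d^*\Big(E_df^{(3)}-\frac dHf\Big),$$
and let $s=D-1_Iv$. By (\ref{diagonal}) and Lemma \ref{extension}, we have on $I$
\begin{align*}
s_0-s&=\E_dU_d-D\\
&=\E_d\Big(\frac{2d}{H}\,\mathrm{Re}(\overline bB_d)+O(L^{-2})\Big)E_d^\flat f+f\,\E_d\frac dHF_d^*+O(Q^{-9}Y).
\end{align*}
By Minkowski's inequality, the first term on the right has $L^2$ norm $\lesssim L^{-1}Z^{1/2}+L^{-2}Y$ on $I$. The second is pointwise $\lesssim L^{-1}(\rho+L^{-1})|f|$, and this is $\lesssim L^{-5/3}|f|$ because $f$ vanishes on $\mathcal{E}$. Combining this with (\ref{s0}), we obtain
\begin{equation}
\label{s}
\begin{aligned}
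\|s_0-s\|_2&\lesssim L^{-1}Z^{1/2}+L^{-5/3}Y,\\
\|s\|_2&\lesssim L^{-1/2}Z^{1/2}+L^{-5/3}Y\lesssim L^{-1}Y.
\end{aligned}
\end{equation}
In view of Lemma \ref{extension} and (\ref{s0}), all the hypotheses of Corollary \ref{transfer} hold.

We now write $f=g-g1_{\mathcal{E}}$. By (\ref{test}), the Cauchy--Schwarz inequality and (\ref{T1}),
$$\Big|\int s\,\overline g\Big|\le V^{1/2}\Big(\E_q\int\nu_q|E_q^\flat s|^2\Big)^{1/2}\lesssim L^{-1/2}\|s\|_2+K^{1/2}Q^{-1/8}Y.$$
By Lemma \ref{exceptional} and (\ref{T2}),
\begin{align*}
\Big|\int s\,\overline g1_{\mathcal{E}}\Big|&\lesssim\Big(\int1_{\mathcal{E}}\,\omega\Big)^{1/2}\Big(\int\omega|s|^2\Big)^{1/2}\\
&\lesssim L^{-1/3}\left(\|s\|_2+L^{1/4}K^{1/2}Q^{-1/8}Y\right).
\end{align*}
Inserting these two bounds and (\ref{s}) into (\ref{Zs}), we arrive at
$$Z\lesssim\left(L^{-5/6}+L^{-1}Y\right)Z^{1/2}+\left(L^{-2}+K^{1/2}Q^{-1/8}\right)Y+L^{-5/3}Y^2.$$
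This is a quadratic inequality in $Z^{1/2}$, and solving it gives the claim.
\end{proof}

Proposition \ref{fourth} and (\ref{YZ}) show that $Y^4\lesssim\delta(1+Y^2)$, and hence $Y\lesssim\delta^{1/4}$. Since also $L^{-2/3}\le\delta^{1/4}$, it follows from (\ref{VY}) that $V\lesssim\delta^{1/4}$. This is Theorem \ref{variance}, and by Section \ref{reductions} it yields Theorems \ref{smooth} and \ref{bilinear} and Corollary \ref{least}.

\begin{thebibliography}{99}

\bibitem{BFI} E. Bombieri, J. B. Friedlander and H. Iwaniec, \emph{Primes in arithmetic progressions to large moduli}, Acta Math. 156 (1986), 203--251.

\bibitem{D} S. Drappeau, \emph{Th\'eor\`emes de type Fouvry--Iwaniec pour les entiers friables}, Compos. Math. 151 (2015), 828--862.

\bibitem{FR} K. Ford and M. Radziwi\l\l, \emph{Sign changes of the Liouville function in arithmetic progressions}, arXiv:2605.03349.

\bibitem{FKM} \'E. Fouvry, E. Kowalski and Ph. Michel, \emph{An inverse theorem for Gowers norms of trace functions over $\mathbf{F}_p$}, Math. Proc. Cambridge Philos. Soc. 155 (2013), 277--295.

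\bibitem{FT} \'E. Fouvry and G. Tenenbaum, \emph{R\'epartition statistique des entiers sans grand facteur premier dans les progressions arithm\'etiques}, Proc. London Math. Soc. 72 (1996), 481--514.

\bibitem{Go} W. T. Gowers, \emph{A new proof of Szemer\'edi's theorem for arithmetic progressions of length four}, Geom. Funct. Anal. 8 (1998), 529--551.

\bibitem{G} A. Granville, \emph{Integers, without large prime factors, in arithmetic progressions, I}, Acta Math. 170 (1993), 255--273.

\bibitem{GT} B. Green and T. Tao, \emph{The primes contain arbitrarily long arithmetic progressions}, Ann. of Math. 167 (2008), 481--547.

\bibitem{H} A. J. Harper, \emph{Bombieri--Vinogradov and Barban--Davenport--Halberstam type theorems for smooth numbers}, arXiv:1208.5992.

\bibitem{IW} A. D. Ionescu and S. Wainger, \emph{$L^p$ boundedness of discrete singular Radon transforms}, J. Amer. Math. Soc. 19 (2006), 357--383.

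\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem{J} S. Jain, \emph{Sums of integers with small prime factors}, arXiv:2611.21136.

\bibitem{MT} K. Matom\"aki and J. Ter\"av\"ainen, \emph{Linnik's problem for multiplicative functions}, arXiv:2605.27833.

\bibitem{Ma} J. Maynard, \emph{Primes in arithmetic progressions to large moduli III: Uniform residue classes}, arXiv:2006.08250.

\bibitem{Mo} Y. Motohashi, \emph{An induction principle for the generalization of Bombieri's prime number theorem}, Proc. Japan Acad. 52 (1976), 273--275.

\bibitem{P1} A. Pascadi, \emph{Smooth numbers in arithmetic progressions to large moduli}, arXiv:2304.11696.

\bibitem{P2} A. Pascadi, \emph{On the exponents of distribution of primes and smooth numbers}, arXiv:2505.00653.

\bibitem{Po1} D. H. J. Polymath, \emph{New equidistribution estimates of Zhang type}, Algebra Number Theory 8 (2014), 2067--2199.

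\bibitem{Po2} D. H. J. Polymath, \emph{Variants of the Selberg sieve, and bounded intervals containing many primes}, Res. Math. Sci. 1 (2014), Art. 12.

\bibitem{Y} Z. Yang, \emph{Smooth numbers in simultaneous arithmetic progressions}, arXiv:2611.01522.

\bibitem{Z} Y. Zhang, \emph{Bounded gaps between primes}, Ann. of Math. 179 (2014), 1121--1174.

\end{thebibliography}

\end{document}
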